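\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{{\bf Z}}
\newcommand{\Q}{{\bf Q}}
\newcommand{\fp}{{\bf F}_p}
\newcommand{\qp}{{\bf Q}_p}
\newcommand{\zp}{{\bf Z}_p}
\newcommand{\HH}{{\bf H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma2}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
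\title{Ramification groups of $p$-adic fields in terms of generators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be the Galois group of the maximal $p$-extension of a finite extension $K$ of $\qp$, for any prime $p$. We describe $G$ together with its ramification filtration, with no restriction on exponent or nilpotency class. The description consists of generators, the relation, and the coproduct of the completed group algebra of $G$, along with generators of the ideal of each ramification group. We use it to find the largest break of every Zassenhaus quotient of $G$ when $\mu_p\subset K$, and to bound the ramification of any mod $p$ representation logarithmically in its dimension.
\end{abstract}

\section{Introduction}

Let $p$ be any prime, and let $K$ be a finite extension of $\qp$ with residue field $k$ and ramification index $e$. We write $G$ for the Galois group of the maximal $p$-extension $K(p)$ of $K$, and $G^v$ for its ramification groups in the upper numbering of \cite{serre}. By theorems of Shafarevich and Demushkin, $G$ is free on $[K:\qp]+1$ generators if $\mu_p\not\subset K$, and otherwise has one more generator and a single relation \cite[Section 7.5]{nsw}. Our aim is to locate the groups $G^v$ in terms of generators.

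Through local class field theory, the $G^v$ govern the unit filtrations of all finite $p$-extensions of $K$, together with their Galois actions. Sharifi \cite{sharifi} found Galois module generators of the higher unit groups of cyclotomic extensions of $\qp$, with a view toward computing conductors. For $G$ itself, the most complete results are those of Abrashkin \cite{ab2,ab3}, which build on his work in characteristic $p$ \cite{ab1}. He treats the largest quotient of $G$ of exponent $p^l$ and nilpotency class less than $p$, for $p$ odd and $\mu_{p^l}\subset K$. The bound on the class comes from the passage to Lie algebras. The constructions of Koch--de Shalit \cite{kds} and Laubie \cite{laubie} have no such bound, but they do not proceed by generators and relations. For unitriangular groups in characteristic $p$, see also Imai \cite{imai}.

We remove all of these restrictions by working with the completed group algebra $\Lambda=\fp[[G]]$ and the ideals
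$$
I^v=\ker\bigl(\Lambda\to\fp[[G/G^v]]\bigr).
$$
Nothing is lost in doing so: if $\Delta$ is the coproduct of $\Lambda$, then
$$
G^v=\{g\in 1+I^v \mid \Delta g=g\otimes g\}.
$$
The field $K$ enters our formulas through a single power series. We choose a totally ramified $\zp$-extension $K_\infty$ of $K$ and a generator $\gamma$ of its Galois group $\Gamma$. Then $\gamma$ acts on the field of norms $F=k((t))$, and the series in question is $\gamma(t)$.

Our main results are Theorems \ref{presentation} and \ref{gensfin}. The first presents $\Lambda$ on a minimal set of generators $X_1,\ldots,X_d$. The Demushkin relation, and certain elements $D_{j,n}$, are power series in the $X_i$ obtained from a quadratic recursion in $F$. The coproduct is given in Proposition \ref{coproduct}. The second theorem states that, if $\psi$ is the Herbrand function of $K_\infty/K$, then $I^v$ is generated by one explicit element attached to $\Gamma$ and the elements
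\begin{equation}\label{formula}
\cF_\beta=\sum(-1)^s\bigl(\lfloor\beta_s\rfloor-\lfloor\beta_{s-1}\rfloor\bigr)D_{j_1,n_1}\cdots D_{j_l,n_l}
\end{equation}
for $\beta\ge\psi(v)$. The sum is over all $1\le s\le l$, all positive $j_1,\ldots,j_l$ prime to $p$, and all nonnegative integers
$$
n_1\ge\cdots\ge n_s<n_{s+1}<\cdots<n_l
$$
such that the partial sums $\beta_i=j_1p^{-n_1}+\cdots+j_ip^{-n_i}$ satisfy $\beta_l=\beta$. As in Abrashkin's work, the description depends on choices, including that of $t$. We do not claim that the generating sets of the $I^v$ are minimal.

These formulas give exact numerical information. Let $G_{(n)}$ be the $n$th term of the Zassenhaus filtration of $G$, and set
\begin{equation}\label{kappa}
\kappa(n)=m+1+\frac{n}{p^m(p-1)}\qquad\text{for } p^m\le n<p^{m+1}.
\end{equation}
For $\mu_p\subset K$, Theorem \ref{largest} shows that the largest upper break of $G/G_{(n+1)}$ is $e\kappa(n)$ if $n=p^m$ and $e\kappa(n)-p^{-m-1}$ otherwise. The case $n<p$ is \cite[Theorem 0.5]{ab2}. It follows that, for every $K$, a representation of dimension $n+1$ in characteristic $p$ of the absolute Galois group has no break beyond $e\kappa(n)$. This may be compared with the discriminant estimates of Moon \cite{moon}. A function of the same shape appears, with the weight in place of $n$, in the bounds of Caruso and Liu for torsion semistable representations \cite{cl}.

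We follow \cite{sharifi} and \cite{ab2} in treating the field of norms first, in Section \ref{inflevel}, and descending to $K$ in Section \ref{finlevel}. Several other ideas come from Abrashkin's work in class less than $p$: the normal form of Section \ref{normal}, the indexing of generators by $\Z[1/p]$, the need to single out a lift of $\gamma$, and the bound on pole orders in Section \ref{breaks}. The pairs $(A,B)$ of Section \ref{structure} are $(\varphi,\Gamma)$-modules in the sense of Fontaine \cite{fontaine}. The recursion for them is the usual one of deformation theory (see \cite{we}), applied to the complex of Herr \cite{herr}.

\section{Preliminaries}\label{prelim}

All homomorphisms of profinite groups are continuous. Set $x=t^{-1}$, and let $\ord$ be the valuation on algebraic extensions of $F$ with $\ord t=1$. For $m\ge0$, set
$$
z_m=\gamma^{p^m}(x)/x-1 \qquad\text{and}\qquad i_m=\ord z_m.
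$$
The inverse $\phi$ of $\psi$ is the continuous function that is the identity on $[0,i_0]$ and has slope $p^{-m-1}$ on $[i_m,i_{m+1}]$.

We use the following facts from \cite[Section 3]{winten}. The group $G$ acts on the maximal $p$-extension $F(p)$ of $F$, extending the action of $\Gamma$ on $F$. This identifies $H=\Gal(K(p)/K_\infty)$ with $\Gal(F(p)/F)$. Let $L\subset K(p)$ be finite and Galois over $K$, and let $M$ be the finite extension of $F$ corresponding to $LK_\infty$, with uniformizer $\pi$ and normalized valuation $v_M$. For an automorphism $g$ of $M$ trivial on the residue field, put $i_M(g)=v_M(g\pi/\pi-1)$. Then for $v>0$, the group $\Gal(LK_\infty/K)^v$ consists of the $g$ in the inertia group with
\begin{equation}\label{wint}
i_M(g)\ge\psi_{M/F}(\psi(v)).
\end{equation}
In particular, $G^v\cap H=H^{\psi(v)}$, and $\Gamma^v$ is generated by $\gamma^{p^m}$ for the least $m$ with $i_m\ge\psi(v)$.

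The substitution $x\mapsto x(1+z)$ defines a ring homomorphism $F\to F[[z]]$. For each separable algebraic $M/F$, it extends uniquely to a homomorphism
$$
\iota\colon M\to M[[z]],\qquad \iota(y)=\sum_{j\ge0}\partial_j(y)z^j,\qquad \partial_0(y)=y.
$$
By uniqueness, $\iota$ commutes with $F$-automorphisms. The operators $x^{-j}\partial_j$ are the Hasse derivatives with respect to $x$, and $\ord\partial_j(y)\ge\ord y$ for $y\in F$. By the \emph{slope} of a series $\sum y_jz^j$, we mean $\limsup_j(-\ord(y_j)/j)$.

The following lemma is a form of the well-known relation between ramification and the splitting of coverings over discs (see \cite{as}).

\begin{lemma2}\label{taylor}
Let $M/F$ be a finite Galois $p$-extension with uniformizer $\pi$. Let $\nu$ be its largest upper break, with $\nu=0$ if it is unramified.
\begin{enumerate}
\item[a.] We have $\ord\partial_j(y)\ge\ord y-j\nu$ for all $y\in M$.
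\item[b.] If $\nu>0$, then $\iota(\pi)$ has slope $\nu$.
\item[c.] Let $g$ be a continuous automorphism of $M$, trivial on the residue field, with $i_M(g)>\psi_{M/F}(\nu)$. Then $z_g=g(x)/x-1$ has $\ord z_g>\nu$, and $g(y)=\sum_j\partial_j(y)z_g^j$ for all $y\in M$.
\end{enumerate}
\end{lemma2}

\begin{proof}
Write $M=k'((\pi))$ and $t=\theta(\pi)$ with $\theta\in k'[[Y]]$. For $h$ in the inertia group of $M/F$, set $u_h=h\pi/\pi-1$. By Weierstrass preparation, $\theta(Y)-t$ is a unit times $\prod_h(Y-h\pi)$. Hence
$$
Z(u)=\frac{t}{\theta(\pi(1+u))}-1
$$
is a unit of $O_M[[u]]$ times $\prod_h(u-u_h)$. Let $\epsilon$ be the maximum of the $\ord u_h$ for $h\neq1$, or $0$ if there is no such $h$. Choose $\varpi\in M$ with $\ord\varpi=\epsilon$, so that $v_M(\varpi)=\psi_{M/F}(\nu)$. By \cite[IV, Lemma 3]{serre}, we have $\nu=\epsilon+\sum_{h\ne1}\ord u_h$. Thus there is $c\in M$ with $\ord c=\nu$ such that
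$$
Z_0(u)=c^{-1}Z(\varpi u)\in u+u^2O_M[[u]].
$$
The inverse $U_0$ of $Z_0$ under composition has integral coefficients, and the inverse of $Z$ is $U(z)=\varpi U_0(z/c)$. The substitution $\pi\mapsto\pi(1+U(z))$ takes $x$ to $x(1+z)$, so it equals $\iota$. This proves part a.

If $\nu>0$, then $\epsilon>0$, and the reduction of $Z_0$ is a polynomial of degree at least $2$. Were the slope of $U$ less than $\nu$, the reduction of $U_0$ would be a polynomial inverse to it, which is impossible. This proves part b. In part c, the element $u_g=g\pi/\pi-1$ has $\ord u_g>\epsilon$, and $z_g=Z(u_g)$. Therefore $\ord z_g>\nu$ and $u_g=U(z_g)$, as required.
\end{proof}

Let $\cC$ be the category of finite local $\fp$-algebras with residue field $\fp$, not necessarily commutative. The maximal ideal of $R\in\cC$ is denoted by $\m$. For a commutative $\fp$-algebra $S$, set
$$
R_S=R\otimes S \qquad\text{and}\qquad R^1_S=1+\m\otimes S.
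$$
Linear maps defined on $S$, such as the $p$th power map $\sigma$, act through the second factor. The \emph{coordinates} of an element of $R_S$ are its coefficients in $S$ with respect to a basis of $R$, and $\ord$ of the element is the minimum of $\ord$ on its coordinates.

For an inverse limit of objects of $\cC$, such as $\Lambda$, these constructions are performed in each finite quotient. By the ideal generated by an element of $\Lambda_{\bar k}$, we mean the smallest closed two-sided ideal of $\Lambda$ modulo which it vanishes. This ideal is generated by the \emph{components} of the element, that is, its images under the linear forms $\bar k\to\fp$.

\begin{lemma2}\label{powers}
Let $M$ and $\nu$ be as in Lemma \ref{taylor}. Suppose that the coordinates of $f\in R^1_M$ generate $M$ over $F$ and that
$\Phi=\iota(f)f^{-1}=\sum_j\Phi_jz^j$
lies in $R_F[[z]]$. Then $\ord\Phi_j\ge-j\nu-C$ for a constant $C$. If $\nu>0$, then
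$$
\limsup_{n\to\infty}\,\bigl(-p^{-n}\ord\Phi_{p^n}\bigr)=\nu.
$$
\end{lemma2}

\begin{proof}
The first statement follows from Lemma \ref{taylor}a. If the second fails, then there is $0<\epsilon\le\nu$ with $\ord\Phi_q\ge-q(\nu-\epsilon)$ for all large powers $q$ of $p$. Let $q\le j<pq$. The $q$th Hasse derivative of $f$ is $x^{-q}\Phi_qf$. Taking the $(j-q)$th Hasse derivative of this, we find
$$
\binom jq\Phi_j=\sum_{i=0}^{j-q}x^q\partial_i(x^{-q}\Phi_q)\,\Phi_{j-q-i}.
$$
The binomial coefficient is prime to $p$, so for large $j$ we have
$$
\ord\Phi_j\ge-q(\nu-\epsilon)-(j-q)\nu-C\ge-j(\nu-\epsilon/p)-C.
$$
The series of slope at most $\nu-\epsilon/p$ form a ring. It contains $\iota(F)$ and the coordinates of $\iota(f)=\Phi f$, so it contains $\iota(M)$. This contradicts Lemma \ref{taylor}b.
\end{proof}

\section{The infinite level}\label{inflevel}

\subsection{Normal forms}\label{normal}

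Let $\HH$ be the field of generalized power series $\sum_{\beta\in\Q}c_\beta x^\beta$ over $\bar k$ such that each nonempty subset of the support has a largest element. It contains $F$ and is algebraically closed (see \cite{kedlaya}). We fix an embedding $F(p)\subset\HH$ over $F$, under which $\ord=-\deg$. Let $\HH_+$ be the subring of series supported in $\Q_{\ge0}$. The constant term $y\mapsto y(0)$ is a ring homomorphism on $\HH_+$.

Fix $\xi\in k$ with $\Tr_{k/\fp}\xi=1$, and set
$$
N=\fp\xi\oplus\bigoplus_{j>0,\ p\nmid j}kx^j.
$$
Then $F=N\oplus(\sigma-1)F$ and $k[x]=N\oplus(\sigma-1)k[x]$. Fix also $\eta\in1+Y\bar k[[Y]]$ with $\sigma\eta=(1+\xi Y)\eta$, where $\sigma$ acts on coefficients.

For $R\in\cC$, we call the elements of $1+\m\otimes N$ \emph{normal}. Given a normal element
$$
A=1+D_0\xi+\sum_{j>0,\ p\nmid j}D_jx^j,\qquad D_0\in\m,\quad D_j\in\m\otimes k,
$$
we set $\eta_A=\eta(D_0)$ and, for $j>0$,
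\begin{equation}\label{Djn}
D_{j,n}=\sigma^{-n}\bigl(\sigma(\eta_A)^{-1}D_j\,\eta_A\bigr)\in\m\otimes\bar k.
\end{equation}
We then define
$$
A_n=1+\sum_jD_{j,n}x^{j/p^n},\qquad \Pi=A_0A_1A_2\cdots,\qquad f_A=\eta_A\,\sigma^{-1}(\Pi).
$$
The product $\Pi$ is to be expanded formally. Only finitely many $j$ occur, and $\m$ is nilpotent. A sum of finitely many well-ordered subsets of $\Q$ is well-ordered, with each element represented in finitely many ways. Applying this to the set of $-j/p^n$, we see that $\Pi\in R^1_{\HH_+}$.

Since $A_0=\sigma(\eta_A)^{-1}A\eta_A$ and $\Pi=A_0\sigma^{-1}(\Pi)$, we have
\begin{equation}\label{frob}
\sigma f_A=Af_A,\qquad f_A(0)=\eta_A.
\end{equation}
The solutions of $\sigma f=Af$ in $R^1_\HH$ are the $f_Ac$ with $c\in1+\m$, so \eqref{frob} characterizes $f_A$. Filtering $R$ by powers of $\m$ turns this equation into a succession of Artin--Schreier equations, so $f_A\in R^1_{F(p)}$. We obtain a homomorphism
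$$
\rho_A\colon H\to1+\m,\qquad hf_A=f_A\,\rho_A(h).
$$

\begin{proposition}\label{normalform}
The map $A\mapsto\rho_A$ is a bijection, natural in $R$, from the normal elements to $\Hom(H,1+\m)$.
\end{proposition}

\begin{proof}
We use induction on the order of $R$. Let $I\subseteq\m$ be a nonzero ideal with $\m I=I\m=0$, and let $\rho$ be given. By induction, there is a normal $A$, unique modulo $I$, with $\rho\equiv\rho_A\bmod I$. Then $\rho-\rho_A\in\Hom(H,I)$. For $a\in I\otimes N$, we have $f_{A+a}=f_A+y$ with $y\in I\otimes F(p)$ and $(\sigma-1)y=a$. Hence $\rho_{A+a}-\rho_A$ is the Artin--Schreier character of $a$. As $N\cong\Hom(H,\fp)$, exactly one $a$ satisfies $\rho_{A+a}=\rho$.
\end{proof}

The next lemma puts a polynomial element in normal form. We will need it for the coproduct.

\begin{lemma}\label{gauge}
Let $A'\in R^1_{k[x]}$ and $\eta'\in R^1_{\bar k}$ satisfy $\sigma\eta'=A'(0)\eta'$. There is a unique $C\in R^1_{k[x]}$ such that $A=\sigma(C)A'C^{-1}$ is normal and $C(0)\eta'=\eta_A$.
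\end{lemma}

\begin{proof}
With $I$ as above, let $C$ lift the unique solution modulo $I$. Adding $c\in I\otimes k[x]$ to $C$ adds $(\sigma-1)c$ to $A$. So $A$ can be made normal, and this determines $c$ up to an element of $I$. Both $C(0)\eta'$ and $\eta_A$ then solve $\sigma y=A(0)y$, and they agree modulo $I$. Their difference therefore lies in $I$, and it vanishes for exactly one choice of $c$.
\end{proof}

\subsection{Special elements}\label{spec}

Fix a normal $A$, and write $f=f_A$. Let $\nabla$ be the operator on $\HH_+$ given by
$$
\nabla\Bigl(\sum c_\beta x^\beta\Bigr)=\sum\lfloor\beta\rfloor c_\beta x^\beta,
$$
and set $\cF=\nabla(\Pi^{-1})\Pi$. This series is supported in $\Q_{\ge1}$.

\begin{lemma}\label{closed}
The coefficient $\cF_\beta$ of $x^\beta$ in $\cF$ is given by \eqref{formula}, in which only finitely many terms are nonzero.
\end{lemma}

\begin{proof}
The series $\Pi$ is the sum of the terms $D_{j_1,n_1}\cdots D_{j_l,n_l}x^{\beta_l}$ with strictly increasing $n_i$. Its inverse $\cdots A_1^{-1}A_0^{-1}$ is the sum of $(-1)^l$ times those with weakly decreasing $n_i$. Consider a nonempty sequence formed of a weakly decreasing part followed by a strictly increasing one. If $s$ is the length of its longest weakly decreasing initial segment, then it can be so divided in exactly two places: after $n_s$ and after $n_{s-1}$. These contribute $(-1)^s\lfloor\beta_s\rfloor$ and $(-1)^{s-1}\lfloor\beta_{s-1}\rfloor$. Finiteness holds for the same reason as for $\Pi$.
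\end{proof}

The series $\Phi=\iota(f)f^{-1}$ is fixed by $H$, so it lies in $R_F[[z]]$. It can be computed directly from $A$. To see this, set
$$
Q_n=\bigl(\sigma^n(A)\cdots\sigma(A)A\bigr)^{-1}\in R^1_{k[x]}.
$$
Then $f=Q_n\,\sigma^{n+1}(f)$, and $\iota$ fixes $p^{n+1}$th powers modulo $z^{p^{n+1}}$. Hence
\begin{equation}\label{Phi}
\Phi\equiv\iota(Q_n)Q_n^{-1}\bmod z^{p^{n+1}}.
\end{equation}

\begin{proposition}\label{key}
For all sufficiently large $n$, we have $\Phi_{p^n}=f\,\sigma^n(\cF)\,f^{-1}$.
\end{proposition}

\begin{proof}
By Lucas' theorem, $\binom j{p^n}\equiv\lfloor j/p^n\rfloor\bmod p$ for $j\ge0$. That is, $\sigma^{-n}\partial_{p^n}=\nabla\sigma^{-n}$ on $k[x]$. By \eqref{Phi}, we therefore have
$$
\sigma^{-n}(\Phi_{p^n})=\nabla(Y)Y^{-1},\qquad
Y=\sigma^{-n}(Q_n)=\sigma^{-n}(f)\,\Pi^{-1}\sigma(\eta_A)^{-1}.
$$
The support of $\Pi^{-1}$ is bounded, and it has a largest element below each positive integer. So there is $\epsilon>0$ such that $\lfloor\beta+\epsilon\rfloor=\lfloor\beta\rfloor$ for all $\beta$ in this support. For large $n$, the support of $\sigma^{-n}(f)$ lies in $[0,\epsilon]$, and then
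$$
\nabla(Y)=\sigma^{-n}(f)\,\nabla(\Pi^{-1})\,\sigma(\eta_A)^{-1}.
$$
Multiplying by $Y^{-1}$ and applying $\sigma^n$ gives the result.
\end{proof}

\begin{corollary}\label{gens}
For $w>0$, we have $\rho_A(H^w)=1$ if and only if $\cF_\beta=0$ for all $\beta\ge w$.
\end{corollary}

\begin{proof}
The coordinates of $f$ generate the fixed field $M$ of $\ker\rho_A$. With $\nu$ as in Lemma \ref{taylor}, we have $\rho_A(H^w)=1$ if and only if $\nu<w$. By Proposition \ref{key}, either $\cF=0$ and $\Phi_{p^n}=0$ for large $n$, or $-p^{-n}\ord\Phi_{p^n}$ tends to $\deg\cF\ge1$. By Lemma \ref{powers}, we have $\nu=0$ in the first case and $\nu=\deg\cF$ in the second. Since $\deg\cF$ belongs to the support of $\cF$, the result follows.
\end{proof}

\section{The finite level}\label{finlevel}

\subsection{Structure of the group algebra}\label{structure}

We now pass from $H$ to $G$. Fix a lift $\tilde\gamma\in G$ of $\gamma$, so that $G$ is the semidirect product of $H$ and $\tilde\gamma^{\zp}$.

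\begin{lemma}\label{pairs}
There is a bijection, natural in $R\in\cC$, between homomorphisms $\rho\colon G\to1+\m$ and pairs $(A,B)$ with $A$ normal, $B\in R^1_F$, and
\begin{equation}\label{commute}
\sigma(B)A=\gamma(A)B.
\end{equation}
It is determined by $\rho|_H=\rho_A$ and $\tilde\gamma f_A=Bf_A\,\rho(\tilde\gamma)$.
\end{lemma}

\begin{proof}
For normal $A$ and $h\in H$, the element $f=f_A$ satisfies
$$
h\tilde\gamma f=\tilde\gamma(f)\,\rho_A(\tilde\gamma^{-1}h\tilde\gamma).
$$
Given $\rho$, take $A$ from Proposition \ref{normalform}. Then $B=\tilde\gamma(f)\rho(\tilde\gamma)^{-1}f^{-1}$ is fixed by $H$, and applying $\sigma$ gives \eqref{commute}. Conversely, given $(A,B)$, the element $c=f^{-1}B^{-1}\tilde\gamma(f)$ is fixed by $\sigma$, so it lies in $1+\m$. Applying $h$ shows that $\rho_A(\tilde\gamma^{-1}h\tilde\gamma)=c^{-1}\rho_A(h)c$. As $c$ has $p$-power order, $\rho_A$ has a unique extension to $G$ taking $\tilde\gamma$ to $c$.
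\end{proof}

With $A=1+a$ and $B=1+b$, equation \eqref{commute} reads
\begin{equation}\label{MC}
\Theta(a,b)=\gamma(a)b-\sigma(b)a,
\end{equation}
where $\Theta\colon N\oplus F\to F$ is the $\fp$-linear map
$$
\Theta(a,b)=(\sigma-1)b-(\gamma-1)a.
$$
Let $\delta$ be $1$ if $\mu_p\subset K$ and $0$ otherwise. Lemma \ref{pairs}, for the dual numbers, puts $\ker\Theta$ in bijection with $\Hom(G,\fp)$. So $\ker\Theta$ has dimension $d=[K:\qp]+1+\delta$. The cokernel of $\Theta$ is $H^1(H,\fp)_\Gamma$. Since $H$ and $\Gamma$ are free pro-$p$ groups, this is $H^2(G,\fp)$, which has dimension $\delta$.

Choose a basis $(a_1,b_1),\ldots,(a_d,b_d)$ of $\ker\Theta$. Choose a linear form $\tau\colon F\to\fp$ whose kernel is the image of $\Theta$, an element $y_0\in F$ with $\tau(y_0)=\delta$, and a linear map $S\colon F\to N\oplus F$ such that
$$
\Theta S(y)=y-\tau(y)y_0.
$$
The decomposition $F=N\oplus(\sigma-1)F$ is computed term by term, and $\gamma-1$ lowers pole orders. These choices thus amount to the row reduction of a triangular matrix built from $\gamma(t)$.

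For words $\alpha$ of length at least $2$ in the letters $1,\ldots,d$, define recursively
\begin{equation}\label{recursion}
y_\alpha=\sum_{\alpha=\alpha'\alpha''}\bigl(\gamma(a_{\alpha'})\,b_{\alpha''}-b_{\alpha'}^{\,p}\,a_{\alpha''}\bigr),\qquad (a_\alpha,b_\alpha)=S(y_\alpha),
\end{equation}
the sum running over factorizations into two nonempty words. Let $X_\alpha$ be the monomial in noncommuting variables $X_1,\ldots,X_d$ attached to $\alpha$, and set
\begin{equation}\label{universal}
A=1+\sum_{|\alpha|\ge1}X_\alpha a_\alpha,\qquad
B=1+\sum_{|\alpha|\ge1}X_\alpha b_\alpha,\qquad
r=\sum_{|\alpha|\ge2}\tau(y_\alpha)X_\alpha.
\end{equation}
Note that $r=0$ if $\delta=0$.

\begin{theorem}\label{presentation}
There is an isomorphism of profinite algebras
$$
\Lambda\cong\fp\langle\langle X_1,\ldots,X_d\rangle\rangle/(r)
$$
under which the inclusion $G\to\Lambda^\times$ corresponds to the pair $(A,B)$ of \eqref{universal}.
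\end{theorem}

\begin{proof}
Let $R\in\cC$. For $u=(a,b)\in\m\otimes(N\oplus F)$, let $Q(u)$ be the right side of \eqref{MC}. Given $X_1,\ldots,X_d\in\m$, induction on the powers of $\m$ shows that
\begin{equation}\label{fixed}
u=\sum_{i=1}^dX_i\,(a_i,b_i)+SQ(u)
\end{equation}
has a unique solution. By \eqref{recursion}, it is $\sum_\alpha X_\alpha(a_\alpha,b_\alpha)$. Applying $\Theta$ gives
$$
\Theta(u)=Q(u)-r(X_1,\ldots,X_d)\,y_0,
$$
so $u$ solves \eqref{MC} if and only if $r(X_1,\ldots,X_d)=0$. Conversely, if $u$ solves \eqref{MC}, then $u-SQ(u)=u-S\Theta(u)$ lies in $\m\otimes\ker\Theta$. Thus \eqref{fixed} holds for a unique tuple $(X_i)$. By Lemma \ref{pairs}, the two algebras pro-represent the same functor on $\cC$, and the theorem follows.
\end{proof}

\begin{example}
Let $p$ be odd and $K=E(\mu_{p^n})$ with $E/\qp$ unramified, as in \cite{sharifi}. For the cyclotomic tower, we may take
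$$
\gamma(t)=1-(1-t)^{1+p^n},\qquad \tau(y)=\Tr_{k/\fp}\Res\frac{y\,dt}{1-t}.
$$
This $\tau$ kills the image of $\Theta$ because $dt/(1-t)$ is logarithmic and fixed by $\gamma$.
\end{example}

From now on, $(A,B)$ denotes the pair \eqref{universal} over $\Lambda$, or its image over a quotient. The $D_{j,n}$ of \eqref{Djn} and the $\cF_\beta$ of \eqref{formula} are then power series in the $X_i$.

It remains to recover $G$ inside $\Lambda$. For $Y$ with coefficients in $\Lambda$, let $Y'$ be the product of its images under the two inclusions $\Lambda\to\Lambda\mathbin{\hat\otimes}\Lambda$. Let $C$ be the element attached to $A'$ and $\eta_A'$ by Lemma \ref{gauge}.

\begin{proposition}\label{coproduct}
The coproduct of $\Lambda$ is given by
$$
\sum_{i=1}^d\Delta(X_i)\,(a_i,b_i)=(1-S\Theta)\bigl(\sigma(C)A'C^{-1}-1,\ \gamma(C)B'C^{-1}-1\bigr).
$$
\end{proposition}

\begin{proof}
Set $A''=\sigma(C)A'C^{-1}$ and $B''=\gamma(C)B'C^{-1}$. The element $Cf_A'$ satisfies \eqref{frob} for $A''$, so it equals $f_{A''}$. An element $h\in H$ multiplies it on the right by $h\otimes h$, and $\tilde\gamma$ takes it to $B''f_{A''}(\tilde\gamma\otimes\tilde\gamma)$. Thus $(A'',B'')$ is the pair attached to $g\mapsto g\otimes g$, which is $(\Delta A,\Delta B)$ by naturality. The formula now follows from \eqref{fixed}.
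\end{proof}

\subsection{Special elements}\label{specfin}

The elements $\cF_\beta$ account for $G^v\cap H$. We need one more element for each break of $K_\infty/K$. For $w>0$, let $J_w$ be the ideal of $\Lambda$ generated by the $\cF_\beta$ with $\beta\ge w$. Applying Corollary \ref{gens} to the finite quotients of $\Lambda$, we see that $J_w$ is also generated by the $h-1$ with $h\in H^w$.

Let $m\ge0$. In each finite quotient of $\Lambda/J_{i_m}$, the extension of $F$ cut out by $\rho_A$ has $\nu<i_m$. By Lemma \ref{powers}, the series $\Phi$ of \eqref{Phi} converges there at $z=z_m$. Set
$$
B_m=\gamma^{p^m-1}(B)\cdots\gamma(B)B,
$$
and let $\cE_m\in(\Lambda/J_{i_m})\otimes k$ be the coefficient of $t^0$ in
$$
B_m^{-1}\,\Phi(z_m)-1.
$$

\begin{proposition}\label{lift}
Let $g\in G^{\phi(i_m)}$ be a lift of $\gamma^{p^m}$. Then
$$
\cE_m=\eta_A(g-1)\eta_A^{-1}\bmod J_{i_m}.
$$
\end{proposition}

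\begin{proof}
We work in a finite quotient $R$ of $\Lambda/J_{i_m}$, with $\rho\colon G\to R^\times$ the resulting map and $f=f_A$. Let $M$ be the extension of $F$ cut out by $\rho|_H$. By \eqref{wint}, we have
$$
i_M(g)\ge\psi_{M/F}(i_m)>\psi_{M/F}(\nu).
$$
Lemma \ref{taylor}c then gives $gf=\Phi(z_m)f$. On the other hand, $g\in\tilde\gamma^{p^m}H$, so Lemma \ref{pairs} gives $gf=B_mf\rho(g)$. Therefore
$$
B_m^{-1}\Phi(z_m)=f\rho(g)f^{-1}.
$$
The right side lies in $R_{\HH_+}$ and has constant term $\eta_A\rho(g)\eta_A^{-1}$.
\end{proof}

\subsection{Generating sets}\label{genfin}

We can now describe the ramification groups. We also write $\cE_m$ for any lift of $\cE_m$ to $\Lambda_k$.

\begin{theorem}\label{gensfin}
Let $v>0$, and let $m$ be least with $i_m\ge\psi(v)$. The ideal $I^v$ is generated by $\cE_m$ and the elements $\cF_\beta$ with $\beta\ge\psi(v)$. The group $G^v$ consists of the elements of $1+I^v$ that are group-like for the coproduct of Proposition \ref{coproduct}.
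\end{theorem}

\begin{proof}
Set $w=\psi(v)$. Upper ramification groups map onto those of quotients, so $\gamma^{p^m}$ has a lift $g\in G^{\phi(i_m)}\subseteq G^v$. Since $G^v\cap H=H^w$ and $\gamma^{p^m}$ generates $\Gamma^v$, the group $G^v$ is generated by $H^w$ and $g$. Thus $I^v$ is generated by $J_w$ and $g-1$. As $J_{i_m}\subseteq J_w$, Proposition \ref{lift} allows us to replace $g-1$ by $\cE_m$. The last statement holds because the group-like elements of $\Lambda$ are those of $G$.
\end{proof}

\begin{remark}
The wild inertia subgroup of $\Gal(\bar K/K)$ is the inverse limit of the groups $\Gal(K'(p)/K')$ over the finite tame extensions $K'/K$. For $v>0$, the group $\Gal(\bar K/K)^v$ is likewise the inverse limit of the $\Gal(K'(p)/K')^{e(K'/K)v}$. Theorem \ref{gensfin} applies to each of these.
\end{remark}

Let us return to unit groups. Let $L/K$ be a finite Galois $p$-extension, let $i$ be a positive integer larger than all of its lower breaks, and set $v=\phi_{L/K}(i)$. Then $G^v=\Gal(K(p)/L)^i$, and reciprocity maps this group onto the $i$th unit group $U_{L,i}$. Writing $\m$ for the maximal ideal of $\Lambda$, we obtain a surjection of left $\Lambda$-modules
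\begin{equation}\label{units}
I^v\to I^v/I^v\m\cong G^v/(G^v)^p[G^v,G^v]\to U_{L,i}/U_{L,i}^p.
\end{equation}
The middle map is the standard isomorphism taking $g-1$ to $g$, and products are understood to be closed.

\begin{corollary}
The images under \eqref{units} of the components of the generators in Theorem \ref{gensfin}, lifted in any way to $U_{L,i}$, generate $U_{L,i}$ as a $\zp[\Gal(L/K)]$-module.
\end{corollary}

\begin{proof}
Generators of $I^v$ as a two-sided ideal generate $I^v/I^v\m$ as a left module. The result follows from Nakayama's lemma.
\end{proof}

\subsection{Largest breaks}\label{breaks}

For a pro-$p$ group $P$, the Zassenhaus subgroup $P_{(n)}$ consists of the $g$ for which $g-1$ lies in the $n$th power of the augmentation ideal of $\fp[[P]]$. Until Corollary \ref{bound}, we assume that $\mu_p\subset K$. Then $e^*=pe/(p-1)$ is an integer divisible by $p$. We begin by choosing a convenient tower.

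\begin{lemma}\label{tower}
After replacing $K$ by a finite unramified extension, we may choose $K_\infty$ so that $i_m=p^me^*$ for all $m\ge0$.
\end{lemma}

\begin{proof}
We may assume that $K$ contains all $p$-power roots of unity in its maximal unramified extension. Let $\omega\in U_{K,e^*}$ be such that $K(\omega^{1/p})/K$ is unramified of degree $p$. By our assumption, $\omega$ is not a root of unity times a $p$th power. So there is a character $\chi\colon K^\times\to\zp$ with $\chi(\omega)=1$. We have $\chi(U_{K,i})=\zp$ for $i\le e^*$, while $U_{K,i+e}=U_{K,i}^p$ for $i>e^*-e$. The $\zp$-extension attached to $\chi$ is therefore totally ramified with upper breaks $e^*+me$. Its lower breaks are the $p^me^*$.
\end{proof}

\begin{lemma}\label{poles}
For a tower as in Lemma \ref{tower}, we may take $y_0=\xi$. For every word $\alpha$ of length $l\ge1$, we then have
$$
\ord a_\alpha\ge1-le^*\qquad\text{and}\qquad \ord b_\alpha^{\,p}\ge-(l-1)e^*.
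$$
\end{lemma}

\begin{proof}
Suppose that $(a,b)\in N\oplus F$ has $\ord\Theta(a,b)\ge-(l-1)e^*$. We claim that $(a,b)$ satisfies the two stated inequalities. If the first fails, then $a$ has a pole of order $j>le^*$ prime to $p$. Then $(\gamma-1)a$ has a pole of order exactly $j-e^*$, again prime to $p$. Any pole of $(\sigma-1)b$ has order divisible by $p$, so $\Theta(a,b)$ has a pole of order at least $j-e^*$. This is a contradiction. The first inequality now gives $\ord(\gamma-1)a\ge1-(l-1)e^*$, hence $\ord(\sigma-1)b\ge-(l-1)e^*$, and the second follows.

The case $l=1$ shows that an integral element of the image of $\Theta$ has constant term of trace $0$. So $\xi$ is not in the image, and we may take $y_0=\xi$. This case also proves the lemma for words of length $1$. For longer words, induction and \eqref{recursion} give $\ord y_\alpha\ge-(l-1)e^*$. The claim then applies, since $\Theta(a_\alpha,b_\alpha)=y_\alpha-\tau(y_\alpha)\xi$.
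\end{proof}

\begin{proposition}\label{vanish}
Take a tower as in Lemma \ref{tower}, and let $R=\Lambda/\m^{n+1}$ with $n\ge1$. Over $R$, we have $\cF_\beta=0$ for $\beta>ne^*-1$ and $\cE_m=0$ for $p^m>n$.
\end{proposition}

\begin{proof}
By Lemma \ref{poles}, the element $D_j$ involves only words of length at least $(j+1)/e^*$. A nonzero term of \eqref{formula} therefore has $\sum_i(j_i+1)\le ne^*$, and so $\beta\le ne^*-1$.

Now let $p^m>n$. By the first part, $R$ is a quotient of $\Lambda/J_{i_m}$. Consider the $k[[t]]$-algebra
$$
\cO=\sum_{j=0}^n\m^j\otimes t^{-je^*}k[[t]]\subset R_F.
$$
It is stable under $\gamma$ and the $\partial_j$. By Lemma \ref{poles}, we have $A\in\cO^\times$ and $B\in1+t^{e^*}\cO$. Elements of $t^{p^me^*}\cO$ have positive order, so it suffices to show that both $B_m$ and $\Phi(z_m)$ lie in the group $1+t^{p^me^*}\cO$.

Let $T$ be the $\fp$-linear operator $Y\mapsto\gamma(Y)B$ on $R_F$. Then $T-1$ maps $t^j\cO$ into $t^{j+e^*}\cO$ for all $j$, so
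$$
B_m-1=(T^{p^m}-1)(1)=(T-1)^{p^m}(1)\in t^{p^me^*}\cO.
$$

Next, extend $\sigma$ to $R_F[[z]]$ by $\sigma(z)=z^p$. By \eqref{Phi}, the series $\Phi$ is the $z$-adic limit of the images of $1$ under the iterates of
$$
Y\mapsto\iota(A)^{-1}\sigma(Y)A.
$$
Set $\mathcal M=z\,\cO[[t^{-ne^*}z]]$. Since $\sigma\cO\subseteq t^{-(p-1)ne^*}\cO$, we have $\sigma\mathcal M\subseteq\mathcal M$. Also, $\iota(A)$ is a unit of $\cO[[z]]$ congruent to $A$ modulo $z$. So the map above preserves $1+\mathcal M$, and $\Phi\in1+\mathcal M$. As $\ord z_m=p^me^*>ne^*$, we obtain $\Phi(z_m)\in1+t^{p^me^*}\cO$.
\end{proof}

\begin{theorem}\label{largest}
Suppose that $\mu_p\subset K$, and let $p^m\le n<p^{m+1}$. The largest upper break of $G/G_{(n+1)}$ is $e\kappa(n)$ if $n=p^m$, and it is $e\kappa(n)-p^{-m-1}$ otherwise. It is attained by an $\fp$-representation of $G$ of dimension $n+1$.
\end{theorem}

\begin{proof}
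Set $w=ne^*$ if $n=p^m$, and $w=ne^*-1$ otherwise. For a tower as in Lemma \ref{tower}, we have
$$
\phi(w)=e^*+me+p^{-m-1}(w-p^me^*),
$$
which is the number in the statement.

For the upper bound, we may replace $K$ by a finite unramified extension. Indeed, this does not change the positive ramification groups, and homomorphisms respect Zassenhaus filtrations. So we may use such a tower. If $\psi(v)>w$, then every $j$ with $i_j\ge\psi(v)$ has $p^j>n$. Theorem \ref{gensfin} and Proposition \ref{vanish} give $I^v\subseteq\m^{n+1}$, that is, $G^v\subseteq G_{(n+1)}$.

For the lower bound, we return to the original $K$. Let $\pi$ be a uniformizer of $K$, let $l=\lceil\log_pn\rceil$, and set $L=K(\pi^{1/p^l})$. The successive layers of $L/K$ are cyclic of degree $p$ with breaks $p^je^*$ for $0\le j<l$, so $\phi_{L/K}(w)=\phi(w)$. Let $V$ be the space of $\fp$-valued functions on the set of $p^l$th roots of $\pi$. The absolute Galois group of $K$ acts on $V$ through a $p$-group, so $V$ has a submodule $V_n$ of dimension $n$. Shapiro's lemma gives a map
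\begin{equation}\label{shapiro}
H^1(K,V_n)\to H^1(K,V)\cong H^1(L,\fp),
\end{equation}
by restriction of cocycles and evaluation at $\pi^{1/p^l}$. Each cocycle with values in $V_n$ defines a unipotent representation on $V_n\oplus\fp$, which factors through $G/G_{(n+1)}$. If its image under \eqref{shapiro} is nontrivial on $U_{L,w}$, then this representation is nontrivial on $G^{\phi(w)}$. It suffices to find such a cocycle.

If $n=p^m$, then $V_n=V$. The Kummer character of a uniformizer of $L$ has break $p^me^*=w$, so we are done.

Otherwise, choose an automorphism of $\bar K/K$ that fixes $\mu_{2p}$ and moves $\pi^{1/p}$. This is possible even for $p=2$, since $\pi$ is not a square in $K(\sqrt{-1})$. It acts on the roots by an affine map $y\mapsto uy+c$ of $\Z/p^l\Z$, with $u\in1+2p\zp$ and $p\nmid c$. Such a map is a single cycle, so $V$ is uniserial. Thus $H^0(K,V/V_n)$ has dimension $1$, and the kernel of \eqref{shapiro} has dimension at most $1$. Both $H^0(K,V_n)$ and, by duality, $H^2(K,V_n)$ are nonzero. The local Euler characteristic formula then shows that the image of \eqref{shapiro} has dimension at least $n[K:\qp]+1$.

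On the other hand, $w<p^le^*$, and there are $ne-1$ positive integers less than $w$ that are prime to $p$. So the characters trivial on $U_{L,w}$ form a space of dimension
$$
1+(ne-1)[k:\fp]<n[K:\qp]+1.
$$
The image of \eqref{shapiro} is not contained in this space.
\end{proof}

\begin{example}
For $K={\bf Q}_2$ and $n=1,\ldots,8$, the largest breaks of $G/G_{(n+1)}$ are
$$
2,\quad 3,\quad \tfrac{13}{4},\quad 4,\quad \tfrac{33}{8},\quad \tfrac{35}{8},\quad \tfrac{37}{8},\quad 5.
$$
\end{example}

Finally, we drop the assumption that $\mu_p\subset K$.

\begin{corollary}\label{bound}
Let $K$ be any finite extension of $\qp$, and let $L/K$ be a finite Galois extension with wild inertia group $P$. If $P_{(n+1)}=1$ with $n\ge1$, then every upper break of $L/K$ is at most $e\kappa(n)$. In particular:
\begin{enumerate}
\item[a.] If $\Gal(L/K)$ embeds in $\mathrm{GL}_{n+1}(\overline{\bf F}_p)$, then the breaks are at most $e\kappa(n)$.
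\item[b.] If $P$ has nilpotency class $c\ge1$ and exponent $p^l$, then the breaks are at most $e(l-1+\kappa(c))$.
\end{enumerate}
The constant $\kappa(n)$ in part a cannot be lowered for any $p$ or $n$.
\end{corollary}

\begin{proof}
The field $K'=L^P(\mu_p)$ is tame over $K$, and $LK'/K'$ has Galois group $P$. Passing from $K$ to $K'$ multiplies both $e$ and the positive upper breaks by $e(K'/K)$. So the first statement follows from Theorem \ref{largest}. In part a, the group $P$ is unitriangular in some basis, so $P_{(n+1)}=1$. In part b, we use the theorem of Jennings and Lazard \cite[Chapters 11 and 12]{ddms} that $P_{(n)}$ is the product of the $C_i(P)^{p^j}$ with $ip^j\ge n$, where $C_i(P)$ is the lower central series. We may thus take $n=cp^{l-1}$, and $\kappa(cp^{l-1})=l-1+\kappa(c)$. The last statement follows from Theorem \ref{largest} on letting $e$ grow.
\end{proof}

\end{document}
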